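# The sharp energy–capacity inequality on open symplectic manifolds: an extension and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frauenfelder, Ginzburg and Schlenk proved the sharp inequality $c^\circ_{HZ}\le e$ on symplectic manifolds that carry an action selector. We prove it without a selector on all tame, strongly semi-positive manifolds, where the best known constant was 4. We then show that some hypothesis at infinity is necessary. By an elementary construction, in every dimension $2n\ge8$ there is an open symplectic manifold containing a set of infinite Gromov width and zero displacement energy. Hofer's pseudo-norm on this manifold vanishes identically.

## 1. Introduction

### Notation

Symplectic manifolds have no boundary, and $\iota_{X_H}\omega=-dH$. For a compactly supported Hamiltonian $K$ with time-one map $\varphi_K$, put
$$\|K\|=\int_0^1(\max K_t-\min K_t)\,dt .$$
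Hofer's pseudo-norm on $\mathrm{Ham}_c(M)$ is $\|\varphi\|=\inf\{\|K\|:\varphi_K=\varphi\}$.

For compact $A\subset M$, the displacement energy $e(A,M)$ is the infimum of $\|\varphi\|$ over all $\varphi$ with $\varphi(A)\cap A=\emptyset$. For general $A$, take the supremum over compact subsets. The stable displacement energy is
$$e_{st}(A,M)=e(A\times S^1,M\times T^*S^1)\le e(A,M).$$

A compactly supported autonomous Hamiltonian is *slow* if it has no non-constant periodic orbit of period at most 1 that is contractible in $M$. Put
$$\bar c(A,M)=\sup\{\max|H| : H\text{ slow},\ \operatorname{supp}H\subset \operatorname{Int}A\}.$$
The Gromov width and the Hofer–Zehnder capacities of [FGS] satisfy $c_G\le c_{HZ}\le c^\circ_{HZ}\le\bar c$.

A symplectic manifold $M^{2n}$ is *tame* (geometrically bounded) if it has an almost complex structure $J$ and a complete metric, with curvature bounded above and injectivity radius bounded below, such that $\omega(v,Jv)\ge C_1|v|^2$ and $|\omega(v,w)|\le C_2|v||w|$ for positive constants $C_1,C_2$. It is *strongly semi-positive* if no class in $\pi_2(M)$ has $\omega>0$ and $2-n\le c_1<0$.

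### Previous results

Extending Hofer's result for $\mathbb R^{2n}$, Frauenfelder, Ginzburg and Schlenk [FGS, Theorem 1 and Corollary 1] proved
$$c_G(A)\le c_{HZ}(A)\le c^\circ_{HZ}(A,M)\le e(A,M) \tag{1}$$
whenever $M$, or an exhaustion of $M$, has an action selector. The best later results known to me are the following.

- Usher [U] proved (1) for all closed manifolds. He deduced it, together with its stable version, for manifolds whose compact pieces embed suitably in closed ones.
- Gürel [G] constructed a selector on tame aspherical manifolds that are wide.
- Sugimoto [Su] proved (1) for all convex manifolds.
- Schlenk [Sc] proved $c^\circ_{HZ}\le 4e_{st}$ for tame manifolds, under a semi-positivity condition.

Usher remarked that extending (1) to all tame manifolds "would almost certainly require fundamentally different methods". Whether (1) holds on every symplectic manifold has remained open; see [CHLS, §2.3.3], [U] and [Su, Question 1]. The paper [FGS] raises this question for $c_G$ (Remark 1.7) and asks whether weak action selectors always exist (Open Problems 1.4).

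### New results

**Theorem A.** *Let $M$ be tame and strongly semi-positive. Then for every $A\subset M$,*
$$c_G(A)\le c_{HZ}(A)\le c^\circ_{HZ}(A,M)\le\bar c(A,M)\le e(A,M).$$
*If $M\times T^*S^1$ is also strongly semi-positive, then $\bar c(A,M)\le e_{st}(A,M)$.*

This replaces Schlenk's constant 4 by 1, which is optimal by [FGS, Remark 1.7]. Both parts apply to all twisted cotangent bundles of closed manifolds and to all tame weakly exact manifolds. The first part also applies to all tame 4-manifolds and to all coverings of closed strongly semi-positive manifolds.

**Theorem B.** *For every $n\ge4$ there is a connected open symplectic manifold $M^{2n}$ with an open subset $U$ such that*
$$c_G(U)=\infty,\qquad e(U,M)=0 .$$
*Hofer's pseudo-norm vanishes identically on $\mathrm{Ham}_c(M)$, and $M$ has no weak action selector.*

**Theorem C.** *For every $n\ge3$ there is a closed contact manifold whose symplectization $S^{2n}$ contains a relatively compact, displaceable open set $V$ with $c^\circ_{HZ}(V,S)=\infty$. No exhaustion of $S$ has a weak action selector. The preimage of $V$ in the universal cover has infinite Gromov width and finite displacement energy.*

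So the questions about arbitrary manifolds have negative answers, and no constant factor repairs (1).

**Relation to [LM].** Lalonde and McDuff [LM] state the inequality $c_G\le 2e$ and the non-degeneracy of Hofer's norm for all symplectic manifolds, deducing them from a general non-squeezing theorem. Theorem B contradicts these statements for arbitrary non-compact manifolds. It does not affect the closed or tame cases. I have not located the step of [LM] that fails.

The proof that $c_G(U)=\infty$ and $e(U,M)=0$ uses only elementary differential topology and is given in full. Theorem C confirms the failure of $c_G\le 2e$ independently, using the Eliashberg–Murphy h-principle.

I do not remove semi-positivity from Theorem A, and I give no counterexample in dimension 4.

### Cutting off

We will use the following observation. Suppose that $K$ has a complete flow, that $K_t$ takes values in an interval of length $l(t)$ containing $0$, and that $\varphi_K$ displaces a compact set $C$. Then
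$$e(C,M)\le\int_0^1 l(t)\,dt, \tag{2}$$
even if $K$ is not compactly supported. To see this, multiply $K$ by a compactly supported function with values in $[0,1]$ that equals 1 near $\bigcup_{t\in[0,1]}\varphi_K^t(C)$.

## 2. Proof of Theorem A

The only analytic input is the following theorem, which builds on McDuff and Slimowitz [MS].

**Minimality theorem** [Sc, Theorem 1.3]. *Let $G$ be a slow Hamiltonian on a tame, strongly semi-positive manifold. Then the path $\varphi_G^t$, $t\in[0,1]$, minimizes Hofer length among paths in $\mathrm{Ham}_c$ homotopic to it with fixed endpoints.*

Schlenk combines this with a curve-shortening procedure, which costs the factor 4. We instead apply it to a commutator, which is itself a slow autonomous flow. The use of commutators in Hofer geometry goes back to Eliashberg–Polterovich [EP] and Sikorav.

Let $H$ be slow, and suppose that $\psi=\varphi_K$ displaces $\operatorname{supp}H$. Put
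$$G=H-H\circ\psi^{-1}.$$
The two summands are slow and have disjoint supports. Hence $G$ is slow and $\|G\|=2\max|H|$.

Write $h_s=\varphi_H^s$ and $\psi_t=\varphi_K^t$, and consider
$$\Gamma(s,t)=h_s\psi_th_s^{-1}\psi_t^{-1},\qquad (s,t)\in[0,1]^2 .$$
Since $\Gamma(s,0)=\Gamma(0,t)=\mathrm{id}$, the paths $\Gamma(\cdot,1)$ and $\Gamma(1,\cdot)$ are homotopic with fixed endpoints. The first is $h_s\circ(\psi h_s^{-1}\psi^{-1})=\varphi_G^s$. The second is the product of the paths $h_1\psi_th_1^{-1}$ and $\psi_t^{-1}$, each of length $\|K\|$. The minimality theorem gives
$$2\max|H|=\|G\|\le2\|K\| . \tag{3}$$
This proves $\bar c\le e$.

For the stable version we use the stabilization of Macarini and Schlenk; see [Sc]. Let $(\theta,I)$ be canonical coordinates on $T^*S^1$. If $\varphi_K$ displaces $\operatorname{supp}H\times S^1$, then it displaces $\operatorname{supp}H\times\{|I|\le\varepsilon\}$ for some $\varepsilon>0$. Choose $\beta:\mathbb R\to[0,1]$ supported in $(-\varepsilon,\varepsilon)$ with $\beta(0)=1$, and put $H'=\beta(I)H(x)$.

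Along an orbit of $H'$, both $I$ and $H(x)$ are constant, and
$$\dot x=\beta(I)X_H,\qquad\dot\theta=\beta'(I)H(x).$$
On a contractible closed orbit the constant $\dot\theta$ vanishes. If the period is at most 1, then $x$ is constant too, because $H$ is slow and $0\le\beta\le1$. So $H'$ is slow. Applying (3) on the tame manifold $M\times T^*S^1$ gives $\max|H|\le\|K\|$. ∎

Tameness and semi-positivity entered only through the minimality theorem. The argument proves $\bar c\le e$ on every manifold where that theorem holds.

## 3. A function on the torus with contractible critical circles

Let $S^1=\mathbb R/\mathbb Z$, and let $D$ be the closed unit disc in $\mathbb R^{n-1}$. A *round circle* of a function on an $n$-manifold is a component of its critical set that is the core $S^1\times\{0\}$ of an embedded $S^1\times D$ on which the function is independent of the $S^1$-coordinate.

**Proposition 1.** *For $n\ge4$ there is a smooth function on $T^n$ whose critical set is a finite union of round circles, each contractible in $T^n$.*

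The idea of trading two critical points for a circle comes from Asimov's round handles [A]. We give a direct proof because we need the circles to be contractible.

In this section $B_r$ is the closed Euclidean ball of radius $r$ about the origin. We fix a cut-off function $\chi$ equal to 1 on $B_1$ and supported in the interior of $B_2$, and put $\chi_r=\chi(\cdot/r)$.

**Lemma 2 (insertion).** *Let $Z$ be a point or a circle, and let $Q$ be a non-degenerate quadratic form on $\mathbb R^m$. Let $\Phi:Z\times\mathbb R^m\to\mathbb R$ be smooth, with $\Phi-Q$ and $d(\Phi-Q)$ bounded. Then $Q$ can be modified in any given neighbourhood of $Z\times\{0\}$ so that, for some $\delta>0$, the new function has the same critical set as $\delta^2\Phi(z,x/\delta)$ and agrees with it near that set.*

*Proof.* Put $\Phi_r=Q+\chi_r(\Phi-Q)$. The differential of the second term is bounded independently of $r\ge1$, while $|dQ|\to\infty$ at infinity. So for large $r$, all critical points of $\Phi_r$ and of $\Phi$ lie in the interior of $Z\times B_r$, where the two functions agree. Take $\delta^2\Phi_r(z,x/\delta)$ with $\delta$ small. ∎

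**Lemma 3 (model).** *Let $\kappa$ be a non-degenerate quadratic form on $\mathbb R^{n-3}$, and put*
$$P(t,y,w,v)=(t^2-1)y+tw^2+\kappa(v).$$
*There is a function $P^\sharp$ on $\mathbb R^n$, equal to $P$ outside a compact set, whose critical set is one round circle.*

*Proof.* The critical points of $P$ are $(\pm1,0,0,0)$.

*Step 1.* Put $Y=y+t/2$ and
$$R=t(w^2+Y^2)-t^3/4+\kappa(v),$$
so that $P+ty^2=R-y$. The homogeneous cubic part of $R$ is critical only at the origin of $\mathbb R^3$. Hence $|dR|\to\infty$ at infinity.

In the coordinates $(t,Y,w,v)$, the critical points of $R-t$ are given by
$$tw=tY=0,\qquad w^2+Y^2=1+3t^2/4,\qquad v=0 .$$
They form the circle $\{t=0,\ w^2+Y^2=1,\ v=0\}$. It is round, by rotational symmetry in $(w,Y)$.

Put $P_1=R-y+\chi_r\cdot(y-t)$. The differential of $P_1-R$ is bounded independently of $r$. So we can fix $r>2$ so large that the circle above is the entire critical set of $P_1$. Outside $B_{2r}$ we have $P_1=P+ty^2$.

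*Step 2.* Choose an even, compactly supported smooth function $\sigma(y)$ with
$$\sigma(y)=y^2\ \text{ for }|y|\le3r,\qquad \Big(\frac{\sigma^2}{4y}\Big)'>-1\ \text{ for }y\ne0 .$$
For example, take $\sigma=2\sqrt{|y|}\,\phi(|y|)$, where $\phi(y)=y^{3/2}/2$ on $[0,3r]$, and $\phi$ later descends to zero so slowly that $(\phi^2)'>-1$.

At a critical point of $P+t\sigma(y)$ we have
$$t^2-1+t\sigma'=0,\qquad tw=0,\qquad 2ty+w^2+\sigma=0,\qquad v=0 .$$
The first equation gives $t\neq0$, so $w=0$. If $y\ne0$, then $t=-\sigma/(2y)$, and the first equation becomes $(\sigma^2/(4y))'=-1$, which is excluded. So the only critical points are $(\pm1,0,0,0)$.

*Step 3.* Put $P_2=P+\chi_{r'}\,t\sigma(y)$ with $r'>3r$. A critical point of $P_2$ has $y\in\operatorname{supp}\sigma$ and satisfies $|dP|\le C(1+|t|)$, with $C$ independent of $r'$. The component $\partial_yP=t^2-1$ then bounds $t$. Next, $\partial_tP=2ty+w^2$ bounds $w$, and $\partial_vP$ bounds $v$. So for large $r'$, all critical points of $P_2$ lie in the interior of $B_{r'}$. By Step 2 they are $(\pm1,0,0,0)$.

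On $B_{3r}\setminus B_{2r}$ both $P_1$ and $P_2$ equal $P+ty^2$. Define $P^\sharp=P_1$ on $B_{3r}$ and $P^\sharp=P_2$ outside $B_{2r}$. ∎

**Lemma 4 (merging).** *Let $\Phi$ be a function on an $n$-manifold, and let $\gamma$ be a smooth embedding of $\mathbb R$ with image in a level set of $\Phi$. Suppose that the only critical points on $\gamma$ are $\gamma(\pm1)$, that they are non-degenerate, and that $\operatorname{ind}\gamma(-1)=\operatorname{ind}\gamma(1)+1$. Then $\Phi$ can be modified inside a coordinate ball, contained in any given neighbourhood of $\gamma$, so that these two points are replaced by one round circle and the rest of the critical set is unchanged.*

*Proof.* We may assume that the level is $0$. Along $\gamma$, the covector $d\Phi$ annihilates $\dot\gamma$. It vanishes only at $t=\pm1$, where its $t$-derivative is non-zero by non-degeneracy. Hence $d\Phi_{\gamma(t)}=(t^2-1)\eta_t$ for a nowhere vanishing conormal field $\eta$.

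Choose tubular coordinates $(t,y,x)\in\mathbb R\times\mathbb R\times\mathbb R^{n-2}$ near $\gamma$ with $dy=\eta$ along $\gamma$. Locally uniformly in $t$,
$$\Phi=(t^2-1)y+Q_t(x)+y\,l_t(y,x)+O(|(y,x)|^3),$$
where $Q_t$ is quadratic and $l_t$ is linear. With $\tau=t\mp1$, the quadratic part of $\Phi$ at $\gamma(\pm1)$ is
$$y\,(\pm2\tau+l_{\pm1}(y,x))+Q_{\pm1}(x).$$
So the forms $Q_{\pm1}$ are non-degenerate, and $\operatorname{ind}Q_{-1}=\operatorname{ind}Q_1+1$.

After a $t$-dependent linear change of $x=(w,v)$, we may assume that $Q_{\pm1}=\pm w^2+\kappa(v)$. Indeed, the two normalizing matrices can be chosen with positive determinant and then joined by a path. Now
$$Q_t=tw^2+\kappa(v)+(t^2-1)S_t(x)$$
for a smooth family of quadratic forms $S_t$. Take $y+S_t(x)$ as the new coordinate $y$. By Taylor's formula,
$$\Phi_\lambda(t,y,x):=\lambda^{-2}\Phi(t,\lambda^2y,\lambda x)\longrightarrow P\qquad(\lambda\to0)$$
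in $C^2$ on compact subsets of $\mathbb R^n$.

Choose $r>1$ such that $P^\sharp-P$ is supported in the interior of $B_r$. For small $\lambda$, the rescaling embeds $B_{2r}$ in the given neighbourhood of $\gamma$, and the only critical points of $\Phi_\lambda$ in $B_{2r}$ are the two given ones. Replace $\Phi_\lambda$ by $\Phi_\lambda+\chi_r(P^\sharp-\Phi_\lambda)$. This equals $P^\sharp$ on $B_r$. On $B_{2r}\setminus B_r$ it is $C^1$-close to $P$, so it has no critical points there. ∎

**Lemma 5.** *On $S^1\times\mathbb R^3$, with coordinates $(\theta,x,y,u)$, there is a function $\Phi$ whose critical set consists of two contractible round circles, and such that $\Phi-(xy+u^2)$ is bounded with bounded differential.*

*Proof.* Let $\beta(x,y)\in[0,1]$ be supported in the unit disc and equal to 1 near $0$. For small $\varepsilon>0$, the function $xy-\varepsilon\beta(x,y)\cos2\pi\theta$ on $S^1\times\mathbb R^2$ has exactly two critical points, $p_-=(0,0,0)$ and $p_+=(\frac12,0,0)$.

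There is a function on $\mathbb R^3$ that equals the first coordinate outside a compact set and has exactly two critical points, non-degenerate of indices 2 and 3, the latter with the larger value [Mi, Lemma 8.2]. After translating and rescaling, the critical values are $-\varepsilon$ and $\varepsilon$, and the compact set lies within distance $O(\varepsilon)$ of the origin. Insert this model near $(\theta,x,y)=(0,2,0)$, using the coordinates $(xy,x-2,\theta)$.

We obtain a Morse function $g$ on $S^1\times\mathbb R^2$, equal to $xy$ outside a compact set, with exactly four critical points:

| point | $p_-$ | $r_-$ | $p_+$ | $r_+$ |
|---|---|---|---|---|
| value | $-\varepsilon$ | $-\varepsilon$ | $\varepsilon$ | $\varepsilon$ |
| index | 1 | 2 | 2 | 3 |

The function $\Phi_0=g+u^2$ has the same critical points, values and indices. We will join the two points on each critical level by an arc as in Lemma 4.

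Fix $c=\pm\varepsilon$, and write $p,r$ for the two critical points on this level. Let $\ell(s)=p+(0,s,-s)$. If $\varepsilon$ is small, then $g(\ell(s))<c$ for all $s\ne0$, and $g(\ell(s))=c-s^2$ near $s=0$. Let $m(s)$ be a negative coordinate axis in a Morse chart at $r$, so that $g(m(s))=c-s^2$.

Since $g$ has no local minimum, every component of $\{g<c\}$ is unbounded. For large $\varrho$, the set $\{g<c,\ x^2+y^2>\varrho^2\}$ has two components, and each meets one of the two rays of $\ell\setminus\{p\}$. So every component of $\{g<c\}$ contains one of these rays. After reversing $\ell$ if necessary, $\ell(s)$ and $m(s)$ lie in the same component of $\{g<c\}$ for small $s>0$.

For small $|s|$, the arcs $s\mapsto(\ell(s),s)$ and $s\mapsto(m(s),s)$ lie in $\{\Phi_0=c\}$ and pass through the two critical points. Their halves $s>0$ lie in the 3-manifold
$$\Sigma=\{\Phi_0=c,\ u>0\},$$
which is the graph of $\sqrt{c-g}$ over $\{g<c\}$. They lie in the same component of $\Sigma$, so by general position we can join them there to form one smooth embedded arc. This arc contains no other critical point, since $u\ne0$ at all its other points.

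The interiors of the arcs for $c=-\varepsilon$ and $c=\varepsilon$ satisfy the hypotheses of Lemma 4. They lie in the disjoint open sets $\{\Phi_0<0\}$ and $\{\Phi_0>0\}$. Apply the lemma to both. Each resulting circle lies in a ball and is therefore contractible. The function $\Phi_0$ has the required bounds, and we changed it only on a compact set. ∎

*Proof of Proposition 1.* Start with $\sum_{i=1}^3\cos2\pi x_i$ on $T^3$. On $\mathbb C\times\mathbb R$, the critical set of
$$|z|^2+y^2+2e^{-|z|^2}$$
consists of a non-degenerate point of index 2 and the round circle $\{|z|^2=\log 2,\ y=0\}$. Use Morse charts and Lemma 2 to insert this function at the minimum, and its negative at the maximum. The critical set of the resulting function $f_0$ on $T^3$ consists of two contractible round circles and finitely many non-degenerate points of index 1 or 2.

Pull $f_0$ back to $T^4=S^1_\theta\times T^3$. There are two kinds of critical components.

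- Near $S^1\times\{\text{point}\}$, the function is a constant plus $\pm(xy+u^2)$ in suitable coordinates. Use Lemma 2 to insert $\pm\Phi$, with $\Phi$ from Lemma 5.
- Near $S^1\times C$, where $C$ is a round circle of $f_0$, the function depends only on the coordinate $q\in\mathbb R^2$ normal to $C$. Add $\varepsilon\beta(q)\cos2\pi\theta$, where $\beta$ is a cut-off equal to 1 near $0$. For small $\varepsilon$, the critical set there becomes the pair of contractible round circles $\{0,\frac12\}\times C$.

This settles $n=4$. For $n>4$, add $\sum_{i>4}\cos2\pi x_i$ on $T^4\times T^{n-4}$. ∎

## 4. Proof of Theorem B

Give $T^*\mathbb R^n$ coordinates $(x,\xi)$ and the form $d\xi\wedge dx$. Let
$$U=\{(x,\xi):|\xi|<1\}.$$
The maps $(x,\xi)\mapsto(\lambda x,\xi/\lambda)$ show that $c_G(U)=\infty$.

The flow of the function from Proposition 1 displaces $U$, except over neighbourhoods of the critical circles. Over such a neighbourhood we will replace the factor $T^*S^1$ by $\mathbb C$, where displacement is possible. This is a local version of Lerman's symplectic cut [L], performed outside $U$.

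### 4.1. Constants

Lift the function of Proposition 1 to a periodic function $f$ on $\mathbb R^n$, and add a constant so that $f\ge0$. Choose disjoint tubes around the critical circles in $T^n$, as in the definition of a round circle.

Because the circles are contractible, these tubes lift to disjoint **compact** tubes $N_j\cong S^1\times D$ in $\mathbb R^n$, finitely many up to translation. In the coordinates $(\theta,q)$ on $N_j$, the function $f$ depends only on $q$. Its critical set is the union of the cores $\{q=0\}$. Let $(I,p)$ be the momenta conjugate to $(\theta,q)$.

By periodicity there are constants $a,b,d,\mu>0$ such that:

- every tube has diameter less than $d$;
- $|I|<a$ and $|p|<b$ at all points of $U$ over a tube;
- $|df|\ge\mu$ outside the interiors of the tubes;
- $|\partial_qf|\ge\mu$ on the part $\frac12\le|q|\le1$ of each tube.

Choose a compactly supported function $h\ge0$ on $\mathbb C$ whose time-one map displaces the disc $\{\pi|z|^2\le2a\}$. A cut-off affine function will do. Choose $\beta:D\to[0,1]$, supported in the interior $\mathring D$ and equal to 1 for $|q|\le\frac12$. Fix $T$ with
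$$T\mu>2,\qquad T\mu>2b+\max h\cdot\max|d\beta| , \tag{4}$$
and put $E=T\max f+\max h$.

### 4.2. The manifold

Choose points $x_k\in\mathbb R^n$, $k\ge1$, such that the closed balls $B(x_k,k+d+2)$ are disjoint and form a locally finite family. Put $s_k(x)=x_k+x/k$.

The *$k$-th batch* consists of those tubes $s_k(N_j)$ that meet $B(x_k,k)$. There are finitely many of them, and they lie in $B(x_k,k+d)$. Transport the coordinates $(\theta,q)$ to these tubes by $s_k$, and again write $(I,p)$ for the conjugate momenta. The map $s_k$ shortens $\partial_\theta$ and $\partial_q$ by the factor $1/k$. Hence
$$|I|<a/k,\qquad|p|<b/k\qquad\text{on $U$ over each tube of batch $k$.} \tag{5}$$

Let $M_0$ be obtained from $T^*\mathbb R^n$ by deleting, for each $k$ and each tube $N$ of batch $k$, the closed set
$$\{(x,\xi): x\in N,\ I\le-a/k\}.$$
Then $M_0$ is open and contains $U$. Its fibres are convex and contain $0$, so it is connected.

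The part of $M_0$ over the interior of a tube $N$ of batch $k$ is $\{I>-a/k\}\times T^*\mathring D$. The formula
$$z=\sqrt{(I+a/k)/\pi}\;e^{2\pi i\theta}$$
identifies it symplectically with $(\mathbb C\setminus\{0\})\times T^*\mathring D$. Using this identification, glue
$$W_N=\mathbb C\times T^*\mathring D$$
to $M_0$. Do this for every tube of every batch, and call the result $M$.

We check that $M$ is Hausdorff. Two points that lie in a common chart $M_0$ or $W_N$ can be separated. It remains to separate a new point $(0,q,p)\in W_N$ from a point outside $W_N$. Choose a closed disc $D'\subset\mathring D$ centred at $q$, and let $W'\subset W_N$ be the part over $D'$.

The set $W'$ is closed in $W_N$ and misses the other charts $W_{N'}$. Its intersection with $M_0$ is the preimage of the compact set $S^1\times D'\subset\mathbb R^n$, so it is closed in $M_0$. Thus $W'$ is a closed neighbourhood of $(0,q,p)$ in $M$ that is contained in $W_N$. This gives the required separation.

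Therefore $M$ is a connected symplectic $2n$-manifold containing $U$ as an open subset. By (5), for $N$ in batch $k$,
$$U\cap W_N\subset\{\pi|z|^2<2a/k,\ |p|<b/k\}. \tag{6}$$

### 4.3. Two Hamiltonians

Fix $k$, and put
$$f_k=\tfrac1k\, f\circ s_k^{-1},\qquad h_k(z)=\tfrac1k\,h(\sqrt k\,z).$$
Then $|df_k|\ge\mu$ outside the interiors of the tubes $s_k(N_j)$. On these tubes, $|\partial_qf_k|\ge\mu/k$ for $|q|\ge\frac12$. The time-one map of $h_k$ displaces $\{\pi|z|^2\le2a/k\}$.

Choose $\rho:\mathbb R^n\to[0,1]$ equal to 1 on $B(x_k,k+d+1)$ and supported in $B(x_k,k+d+2)$. On $M_0$ define
$$F(x,\xi)=T\rho(x)f_k(x).$$
Over every tube of every batch, $F$ depends only on $q$. So $F$ extends smoothly to $M$. Its flow on $M_0$ is $\xi\mapsto\xi-t\,dF(x)$. This preserves $I$ over each closed tube, and hence preserves $M_0$. On $W_N$ the flow fixes $z$ and $q$ and translates $p$. Thus the flow of $F$ is complete.

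Define
$$G=\beta(q)\,h_k(z)$$
on each $W_N$ with $N$ in batch $k$, and $G=0$ elsewhere. This function is smooth, because the part of $W_N$ over $\operatorname{supp}\beta$ is closed in $M$. Its flow is complete, and on these $W_N$ it is given by
$$\varphi_G^t(z,q,p)=\big(\varphi_{h_k}^{t\beta(q)}(z),\ q,\ p-t\,h_k(z)\,d\beta(q)\big).$$

**Claim.** *If $(x,\xi)\in U$ and $x\in B(x_k,k)$, then $\varphi_F\varphi_G(x,\xi)\notin U$.*

*Proof.* Suppose first that $x$ is not in the interior of a tube of batch $k$. By the definition of the batch, $x$ is then not in the interior of any $s_k(N_j)$. The flow of $G$ fixes $(x,\xi)$, and $\varphi_F$ sends it to $(x,\xi-T\,df_k(x))$. The new covector has norm greater than $T\mu-1>1$.

Otherwise the point is some $(z,q,p)\in W_N$ with $N$ in batch $k$. Its image is
$$\big(\varphi_{h_k}^{\beta(q)}(z),\ q,\ p-h_k(z)\,d\beta(q)-T\,\partial_qf_k(q)\big).$$
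If $|q|\le\frac12$, then $\beta(q)=1$, and the first coordinate lies outside $\{\pi|z|^2\le2a/k\}$. If $|q|>\frac12$, then by (4) the last coordinate has norm at least
$$\tfrac1k\big(T\mu-b-\max h\cdot\max|d\beta|\big)>b/k .$$
In both cases (6) shows that the image is not in $U$. ∎

We have $0\le F\le T\max f/k$ and $0\le G\le\max h/k$. Concatenate the two flows and apply (2). This gives
$$e(C,M)\le E/k\qquad\text{for every compact $C\subset U$ lying over $B(x_k,k)$.} \tag{7}$$

### 4.4. Conclusion

**Displacement energy.** Let $C\subset U$ be any compact set. For all large $k$, its translate by $(x_k,0)$ lies over $B(x_k,k)$. The translation is generated by $\langle x_k,\xi\rangle$, whose flow preserves $U$. Cutting off this Hamiltonian inside $U$, we obtain an element of $\mathrm{Ham}_c(M)$ that carries $C$ to its translate.

Displacement energy is invariant under symplectomorphisms of $M$. So (7) gives $e(C,M)\le E/k$ for all large $k$. Hence $e(U,M)=0$.

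**Selectors.** Suppose that $\sigma$ is a weak action selector on $M$. Let $H\not\equiv0$ be a simple Hamiltonian, in the sense of [FGS], supported in $U$. Axiom (AS2) and Theorem 1(i) of [FGS] give $0<\sigma(H)\le e(U,M)=0$, a contradiction.

**Hofer's pseudo-norm.** We follow [EP]. The elements of pseudo-norm zero form a normal subgroup $\mathcal N\subset\mathrm{Ham}_c(M)$. Take non-commuting $\varphi_1,\varphi_2\in\mathrm{Ham}_c(U)$. If $\psi$ displaces the union of their supports, then $\psi\varphi_1^{-1}\psi^{-1}$ commutes with $\varphi_2$. Hence
$$[\varphi_1,\varphi_2]=[[\varphi_1,\psi],\varphi_2],\qquad\text{so}\qquad \|[\varphi_1,\varphi_2]\|\le4\|\psi\| .$$
Since $e(U,M)=0$, the non-trivial commutator $[\varphi_1,\varphi_2]$ lies in $\mathcal N$.

The kernel of the Calabi homomorphism consists of the maps $\varphi_K$ with $\int_0^1\!\int_MK_t\,\omega^n\,dt=0$. It contains all commutators. On a connected open symplectic manifold it is a simple group, by Banyaga's theorem [B]. It is therefore contained in $\mathcal N$.

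Finally, $M$ has infinite volume. So for any $K$ there is a Hamiltonian $H$ with the same integral and with $\|H\|$ arbitrarily small. Then $\varphi_K\varphi_H^{-1}\in\mathcal N$, and so $\|\varphi_K\|\le\|H\|$. Hence $\|\varphi_K\|=0$. ∎

## 5. Proof of Theorem C

This section is independent of Sections 3 and 4. We use two known results.

1. Any contact structure in dimension at least 5 can be changed inside a Darboux chart so that it contains a small plastikstufe with spherical core and trivial rotation [MNPS]; see also [Mu].
2. If a contact manifold contains such a plastikstufe, then every formal Lagrangian embedding of a closed manifold into its symplectization is isotopic to an exact Lagrangian embedding. This is [Mu, Theorem 1], a consequence of [EM] and [MNPS].

The symplectization of the unit cotangent bundle $T^n\times S^{n-1}$ is the complement of the zero section in $T^*T^n$. It contains the $\pi_1$-injective Lagrangian torus $T^n\times\{\xi_0\}$. Apply the first result in a chart whose closure is disjoint from the projection of this torus, and let $S$ be the new symplectization. The torus is still Lagrangian in $S$. By the second result it is isotopic to an exact Lagrangian torus $L$, which is again $\pi_1$-injective.

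As observed in [Mu], the Liouville flow moves $L$ off itself through exact Lagrangians. So $L$ is displaced by a compactly supported Hamiltonian diffeomorphism. The same holds for a small Weinstein neighbourhood $V=T^n\times\{|\xi|<\varepsilon\}$.

Consider a compactly supported function of $|\xi|$ on $V$. Its non-constant closed orbits are non-contractible in $V$, and hence in $S$. Such functions can be chosen simple, with arbitrarily large maximum. Thus $c^\circ_{HZ}(V,S)=\infty$, while $e(V,S)<\infty$.

Since $S$ is exact, a weak action selector for an exhaustion would be an action selector [FGS, Remark 1.1]. It would then imply (1), which fails for $V$.

Finally, pass to the universal cover $\widetilde S$, as in Lalonde–Polterovich [LP]. The preimage $\widetilde V$ contains $\mathbb R^n\times\{|\xi|<\varepsilon\}$, so $c_G(\widetilde V)=\infty$. Lifting a Hamiltonian that displaces $V$ and applying (2) gives $e(\widetilde V,\widetilde S)<\infty$. ∎
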